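\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ok}{\widetilde{\mathcal{O}}_k}
\newcommand{\adh}{\sigma}
\newcommand{\sm}{\setminus}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Lean decompositions in single-exponential and near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that takes a graph with $n$ vertices and $m$ edges and an integer $k$, runs in time $2^{\Oh(k)}n\log^{\Oh(1)}n+\Oh(m)$, and with high probability returns a $k$-lean tree decomposition. In particular,
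\begin{itemize}
\item adjacent bags share at most $k$ vertices, and
\item all bags are $(i,i)$-unbreakable, for all $i\le k$ at once.
\end{itemize}
The best previous running times close to linear were $k^{\Oh(k^2)}n+\Oh(m)$ for a $k$-lean decomposition, and $k^{\Oh(k)}m\log^{\Oh(1)}n$ for a decomposition with weaker guarantees.

We also show that the exponential dependence on $k$ disappears if a logarithmic loss is accepted. A decomposition with adhesions of size at most $3k$ and $(\Oh(k\log k),k)$-unbreakable bags can be computed deterministically in polynomial time. Polynomial-time constructions were previously given for edge cuts only.

Both algorithms shrink a bag by exchanging many of its vertices at once. In the first one, the exchanges are found by dynamic load balancing.
\end{abstract}

\section{Introduction}

Many parameterized algorithms for cut problems begin by breaking the graph along small separators until the pieces are highly connected. The idea goes back to the algorithm of Kawarabayashi and Thorup for \textsc{$p$-Way Cut}~\cite{KT} and to the randomized contractions of Chitnis et al.~\cite{CCHPP}. Cygan, Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh~\cite{CLPPS} recorded the outcome of this process in one tree decomposition, and used it to prove that \textsc{Minimum Bisection} is fixed-parameter tractable. Such decompositions now also underlie approximation schemes~\cite{LSS}, model checking algorithms, and connectivity oracles~\cite{PSSTV}.

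We recall the definitions. A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\sm B$ and $B\sm A$. Its \emph{order} is $|A\cap B|$. In a tree decomposition $(T,\beta)$, the \emph{adhesion} of an edge $tt'$ of $T$ is $\adh(tt')=\beta(t)\cap\beta(t')$.

\begin{definition}
A set $S\subseteq V(G)$ is \emph{$(q,k)$-unbreakable} if $\min(|A\cap S|,|B\cap S|)\le q$ for all separations $(A,B)$ of order at most $k$.
\end{definition}

Cygan, Komosa, Lokshtanov, Pilipczuk, Pilipczuk, Saurabh, and Wahlstr\"om~\cite{CKL} reached the optimal parameters. In time $2^{\Oh(k\log k)}n^{\Oh(1)}$ they compute a decomposition whose adhesions have size at most $k$ and whose bags are $(i,i)$-unbreakable for all $i\le k$. Their method comes from the lean decompositions of Thomas~\cite{Thomas}, in the treatment of Bellenbaum and Diestel~\cite{BD}. The following truncated version is due to Carmesin et al.~\cite{CDHH}.

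\begin{definition}
A tree decomposition $(T,\beta)$ is \emph{$k$-lean} if its adhesions have size at most $k$ and the following holds for all nodes $t_1,t_2$. If a separation $(A_1,A_2)$ of order $\ell\le k$ satisfies $|A_j\cap\beta(t_j)|>\ell$ for $j=1,2$, then some edge of the $t_1$--$t_2$ path in $T$ has an adhesion of size at most $\ell$.\footnote{In the indexing of~\cite{Kor} this is called $(k+1)$-lean.}
\end{definition}

The case $t_1=t_2$ says exactly that each bag is $(i,i)$-unbreakable for all $i\le k$.

The authors of~\cite{CKL} asked two questions about their running time: whether it can be made near-linear in the size of the graph, and whether the factor depending on $k$ can be made $2^{\Oh(k)}$. On the first question, Anand, Lee, Li, Long, and Saranurak~\cite{ALLLS} obtained time $(k/\varepsilon)^{\Oh(k/\varepsilon)}m^{1+\varepsilon}$, with unbreakability and adhesion $\Oh(k/\varepsilon)$. Korhonen~\cite{Kor} computed a $k$-lean decomposition in time $k^{\Oh(k^2)}n+\Oh(m)$. Anand, Lee, Long, and Saranurak~\cite{ALLS} obtained $(5k,k)$-unbreakable bags and adhesion $4k$ in time $k^{\Oh(k)}m\log^{\Oh(1)}n$. They name a $k$-lean decomposition in time $k^{\Oh(k)}m$, or even $2^{\Oh(k)}m$, as the ``ideal and final goal'' of this line of work.

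The constructions in the literature with a better dependence on $k$ give bags that are unbreakable only by \emph{edge} cuts. Kumabe~\cite{Kum} and Anand, Kipouridis, and W\k{e}grzycki~\cite{AKW} do so in time $2^{\Oh(k)}n^{\Oh(1)}$, losing constant factors in the parameters. In polynomial time, Lokshtanov, Saurabh, and Surianarayanan~\cite{LSS} obtain $q=(k+1)^5$ with adhesion $k$. Li and Vaughn~\cite{LV} obtain $\Oh(k\log^2n\log\log n)$ for both parameters in near-linear time.

\paragraph*{Our results}
Our main theorem gives both improvements asked for in~\cite{CKL} in a single algorithm, and for the stronger notion of leanness.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a graph $G$ with $n$ vertices and $m$ edges and an integer $k\ge1$, runs in time $2^{\Oh(k)}n\log^{\Oh(1)}n+\Oh(m)$ and with high probability returns a $k$-lean tree decomposition of $G$.
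\end{theorem}

This reaches the stronger form of the goal of~\cite{ALLS} up to a polylogarithmic factor, and reaches it exactly when $k\ge\log\log n$. For constant $k$, Korhonen's algorithm remains faster, and it is deterministic while ours is Monte Carlo.\footnote{The decomposition of~\cite{CKL} is also \emph{compact}. We do not enforce this normal form in Theorem~\ref{thm:main}.}

Our second theorem shows that exponential time is needed at most for the last logarithmic factor in the parameters.

\begin{theorem}\label{thm:poly}
Given a graph $G$ and an integer $k\ge1$, each of the following can be computed deterministically in time polynomial in $n$ and $k$:
\begin{enumerate}
\item[(a)] a tree decomposition with adhesions of size at most $3k$ and $(\Oh(k\log(k+1)),k)$-unbreakable bags;
\item[(b)] a tree decomposition with adhesions of size at most $k$ and $((k+1)^2,k)$-unbreakable bags.
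\end{enumerate}
\end{theorem}

Part (b) extends the theorem of~\cite{LSS} to vertex separations and lowers its exponent from $5$ to $2$. Part (a) is close to the limit of polynomial time. In a graph of treewidth less than $k$, every set has a $2/3$-balanced separation of order at most $k$, so a $(q,k)$-unbreakable bag has at most $3q$ vertices. Hence $q=\Oh(k)$ would give a constant-factor approximation of treewidth, which is ruled out under the Small Set Expansion Hypothesis~\cite{WAPL}.

\paragraph*{Our techniques}
The core task is to find one bag $S$ when every separation of order at most $k$ has a clearly identified small side. We need that no small side contains more vertices of $S$ than the order of its separation. A violation may consist of many connected pieces that share their neighbors, like a violator of Hall's condition. Searching for one is the source of the factor $k^{\Oh(k)}$ in~\cite{CKL,ALLS}.

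We do not search for it. Instead, each vertex $x\in S$ \emph{proposes} a separator $\Gamma(x)$ that cuts $x$ off from the bulk of the graph. If some set $J\subseteq S$, of any size, has $|\Gamma(J)|<|J|$, then replacing $J$ by $\Gamma(J)$ makes $S$ smaller. Three ingredients turn this into an algorithm.

First, we give up the bound on adhesions during the search, and require only that each component of $G-S$ lies \emph{inside} some small side. This property survives every replacement, and the bound on adhesions returns by itself at a local optimum.

Second, a violation of bounded size cannot be scheduled even with $1/k$ spare capacity. A load balancing scheme, in the style of dynamic densest subgraph algorithms~\cite{SW}, therefore finds a set $J$ with a proportional gain, in time near-linear in $|J|$. The total cost is paid for by the decrease of $|S|$.

Third, we sample the proposals so that a given violation is visible with probability $2^{-\Oh(k)}$. This step is related to shadow removal~\cite{MR,Chu}. It relies on submodularity and on a correlation inequality.

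Around this core we use the doubly well-linked separations of Korhonen~\cite{Kor} and the local important separators of~\cite{ALLS}. For Theorem~\ref{thm:poly}(a) we keep the relaxed invariant and find the replacements by rounding a linear program.

\section{Preliminaries}

We identify components with their vertex sets, and write $N(C)$ and $N[C]$ for open and closed neighborhoods and $\|G\|=|V(G)|+|E(G)|$. The letter $n$ always refers to the original input. We write $\Ok(f)$ for $2^{\Oh(k)}f\log^{\Oh(1)}n$. \emph{With high probability} means with failure probability at most $(2^kn)^{-a}$, for any desired constant $a$.

\paragraph*{Toolbox}
We use three results from the literature.

\begin{lemma}[\cite{NI}; see also~\cite{Kor}]\label{lem:NI}
In time $\Oh(\|G\|)$ one can find a spanning subgraph $G'$ of $G$ with at most $(k+1)|V(G)|$ edges that has the same separations of order at most $k$ as $G$.
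\end{lemma}

A $k$-lean decomposition of $G'$ is also one of $G$. Indeed, an edge of $G$ contained in no bag would cross the separation defined by some edge of the tree.

\begin{lemma}[\cite{FM}]\label{lem:FM}
There is an integer constant $c\ge20$ such that for every graph $G$ on $p\ge ck$ vertices, a uniformly random set $W$ of $ck$ vertices has the following property with probability at least $1/2$. For every $Y$ with $|Y|\le k$ and every component $D$ of $G-Y$, the ratios $|D\cap W|/|W|$ and $|D|/p$ differ by at most $1/20$.
\end{lemma}

For a $v$--$t$ separator $X\subseteq V(G)\sm\{v,t\}$, its \emph{side} is the component of $G-X$ containing $v$, and its \emph{volume} is the sum of the degrees in the side. It is \emph{important} if it is inclusion-wise minimal and no $v$--$t$ separator of size at most $|X|$ has a side that strictly contains that of $X$. At most $4^k$ important $v$--$t$ separators have size at most $k$~\cite{Marx,CLL}.

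\begin{lemma}[\cite{ALLS}]\label{lem:local}
Given access to the adjacency lists of $G$, vertices $v,t$, and integers $k,\nu$, one can list in time $\Ok(\nu)$ some $v$--$t$ separators of size at most $k$ and volume at most $\nu$, together with their sides. With high probability the list contains all important ones that meet these bounds.
\end{lemma}

\paragraph*{Anchors}
Let $c$ be as in Lemma~\ref{lem:FM}. A set $W$ of $ck$ vertices is an \emph{anchor} if for every $Y$ with $|Y|\le k$, some component of $G-Y$ contains more than $3/4$ of $W$. By grouping components, $W$ fails to be an anchor if and only if some separation $(A,B)$ of order at most $k$ has $|A\cap W|,|B\cap W|\ge|W|/4$. We can find such a separation, or certify that $W$ is an anchor, in time $2^{\Oh(k)}\|G\|$ by a flow computation for each pair of subsets of $W$.

Given an anchor $W$, a set $C$ is \emph{small} if $|N(C)|\le k$ and $|C\cap W|<|W|/4$. A set with at most $k$ neighbors is either small or contains more than $3/4$ of $W$. This has two consequences.
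\begin{enumerate}
\item[(A1)] A set that has at most $k$ neighbors and lies in the union of two small sets is small. In particular, the components of a small set are small.
\item[(A2)] For every separation $(A,B)$ of order at most $k$, one of $A\sm B$ and $B\sm A$ is small.
\end{enumerate}

\paragraph*{Well-linked parts}
A \emph{part} is a pair $(P,X)$ of disjoint vertex sets with $N(P)\subseteq X$. Let $G_P$ be the graph on $P\cup X$ formed by the edges with an endpoint in $P$. The \emph{torso} of the part is $G[P\cup X]$ with $X$ turned into a clique. The part is \emph{well-linked} if every separation $(A,B)$ of $G_P$ satisfies
\begin{equation}\label{eq:wl}
\min(|X\sm A|,|X\sm B|)\le|A\cap B\cap P|.
\end{equation}
In that case~\eqref{eq:wl} also holds for all separations of $G$, by restriction. Inequality~\eqref{eq:wl} is equivalent to $\min(|X\cap A|,|X\cap B|)\le|A\cap B|$, so it can be tested by $2^{\Oh(|X|)}$ flow computations in $G_P$.

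If $(A,B)$ violates~\eqref{eq:wl}, then \emph{splitting} replaces $(P,X)$ by the two parts
\[
\bigl(P\sm B,\ (X\cap A)\cup(A\cap B)\bigr)\qquad\text{and}\qquad\bigl(P\sm A,\ (X\cap B)\cup(A\cap B)\bigr).
\]
In both, the second set is smaller than $X$. The vertices of $A\cap B\cap P$, of which there are fewer than $|X|$, are \emph{released}.

\paragraph*{Refinement}
A \emph{lean witness} is a tuple $(t_1,t_2,Z_1,Z_2)$ with $Z_j\subseteq\beta(t_j)$ and $|Z_1|=|Z_2|=z\le k+1$, such that all adhesions on the $t_1$--$t_2$ path have size at least $z$, but $G$ has fewer than $z$ disjoint $Z_1$--$Z_2$ paths. A decomposition with adhesions of size at most $k$ and no lean witness is $k$-lean. We need the following form of the step of Bellenbaum and Diestel~\cite{BD}. Appendix~\ref{app} contains a proof.

\begin{lemma}\label{lem:refine}
Given a tree decomposition with adhesions of size at most $k$ and a lean witness $(t_1,t_2,Z_1,Z_2)$, one can compute in polynomial time a new tree decomposition with adhesions of size at most $k$, with the following properties. Every old node $t$ is either replaced by at most one node, with a bag of size at most $|\beta(t)|$, or is \emph{divided} into two nodes, whose bags are smaller than $\beta(t)$ and have total size at most $|\beta(t)|+2k$. Some node on the $t_1$--$t_2$ path is divided.
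\end{lemma}

\section{Finding a central bag}

In this section $G$ is a connected graph with a given anchor $W$.

\begin{definition}
A set $S\subseteq V(G)$ is \emph{covering} if every component of $G-S$ is contained in a small set. A \emph{witness} for $S$ is a small set $C$ with $|N[C]\cap S|>|N(C)|$. A \emph{central bag} is a covering set that has no witness.
\end{definition}

Our goal is the following statement.

\begin{theorem}\label{thm:central}
With high probability, a central bag can be found in time $\Ok(\|G\|)$.
\end{theorem}

We record three simple facts.
\begin{enumerate}
\item[(C1)] A covering set has more than $k$ vertices, because $W$ is an anchor.
\item[(C2)] If $S$ is covering and has no connected witness, then every component $D$ of $G-S$ is small. Indeed, $D$ lies in a connected small set $C$, and $|N(D)|\le|N[C]\cap S|\le|N(C)|\le k$.
\item[(C3)] If $S$ has no witness, $(A,B)$ has order at most $k$, and $C=A\sm B$ is small, then $|A\cap S|\le|A\cap B|$. Indeed, $|A\cap S|\le|N[C]\cap S|+|(A\cap B)\sm N(C)|$.
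\end{enumerate}

\subsection{Swap step}

A \emph{proposal} $\Gamma(x)$ of a vertex $x\in S$ is either $\{x\}$, or $N(C)$ for a small set $C$ containing $x$. As $G$ is connected, proposals are nonempty. For $J\subseteq S$ put $\Gamma(J)=\bigcup_{x\in J}\Gamma(x)$. \emph{Swapping} $J$ replaces $S$ by $S'=(S\sm J)\cup\Gamma(J)$.

\begin{lemma}\label{lem:swap}
If $S$ is covering, then so is $S'$.
\end{lemma}
\begin{proof}
Let $D$ be a component of $G-S'$. If $D$ avoids $S$, then it lies in a component of $G-S$. Otherwise it contains some $x\in J$. Since $\Gamma(x)\subseteq S'$, we have $\Gamma(x)=N(C)$ for a small set $C\ni x$, and hence $D\subseteq C$.
\end{proof}

Profitable swaps are found by the following data structure, which adapts the load balancing of~\cite{SW}.

\begin{lemma}\label{lem:balance}
Consider a changing set of jobs, where each job $x$ has a nonempty set $\Gamma(x)$ of at most $k$ out of $n$ machines. There is a data structure that supports insertions and deletions of jobs, and a query that either
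\begin{enumerate}
\item[(i)] returns a nonempty set $J$ of jobs with $|\Gamma(J)|\le(1-\frac1{4k})|J|$, or
\item[(ii)] certifies that $|\Gamma(J)|\ge|J|$ for every set $J$ of at most $k+1$ jobs.
\end{enumerate}
The amortized time is $(k\log n)^{\Oh(1)}$ per operation and per returned job.
\end{lemma}
\begin{proof}
Let $h=\lceil16k\ln n\rceil$, $b=2kh$, and $L=b(1+1/k)=b+2h$. Each job $x$ has $b$ tokens, and each token is either waiting or placed on a machine of $\Gamma(x)$. The \emph{load} of a machine is the number of tokens on it. All loads stay at most $L$.

After any token is placed or removed we \emph{rebalance}: while some token can move to a machine of its job whose load is lower by at least $2$, we move it. A move does not raise the maximum load, and it lowers the sum of squared loads by at least $2$. Placing a token raises this sum by less than $2L$. So there are at most $L$ moves per placed token in total. To find moves, each machine $u$ keeps a heap of the placed tokens that are allowed to use $u$, keyed by the load of their current machine. We also list the machines whose top key exceeds their own load by at least $2$. A change of one load affects at most $kL$ heap entries.

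An insertion creates $b$ waiting tokens, and a deletion removes the tokens of the job. A query places waiting tokens one at a time, until none is left or some machine has load $L$.

Suppose all tokens are placed and all loads are below $L$. If $j+1$ jobs used only $j\le k$ machines, one of these machines would have load at least $b(j+1)/j\ge L$. So (ii) holds.

Suppose instead that a machine $u$ has load $L$. Put $M_0=\{u\}$. Let $J_i$ be the set of jobs with a token on $M_i$, and let $M_{i+1}=M_i\cup\Gamma(J_i)$. Since no move is possible, all loads on $M_i$ are at least $L-i$. Stop at the first $i$ with $|M_{i+1}|\le(1+\frac1{8k})|M_i|$. As $(1+\frac1{8k})^h\ge n$, we have $i<h$. Thus $b|J_i|\ge(b+h)|M_i|$, and
\[
|\Gamma(J_i)|\le\frac{1+1/(8k)}{1+1/(2k)}\,|J_i|\le\Bigl(1-\frac1{4k}\Bigr)|J_i|.
\]
We return $J_i$. The search inspects only the tokens on $M_i$, and $|M_i|\le|J_i|$.
\end{proof}

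A \emph{rule} assigns a proposal to every $x\in S$, for every covering set $S$. It \emph{exposes} $S$ if $|\Gamma(J)|<|J|$ for some $J\subseteq S$ of size at most $k+1$. It is \emph{local} if the proposals for $S=V(G)$ can be computed in time $\Ok(\|G\|)$, and after any swap of a set $J$ the new and the changed proposals can be computed in time $\Ok(|J|)$.

\begin{lemma}\label{lem:search}
Given $\Ok(1)$ local rules, one can find in time $\Ok(\|G\|)$ a covering set that none of them exposes.
\end{lemma}
\begin{proof}
Start with $S=V(G)$. For each rule keep the structure of Lemma~\ref{lem:balance}, with $S$ as the jobs and $V(G)$ as the machines. Query all structures. If one returns $J$, swap $J$ using the proposals of that rule, update all structures, and repeat. Otherwise stop. The set $S$ stays covering by Lemma~\ref{lem:swap}. A swap costs $\Ok(|J|)$ amortized time and decreases $|S|$ by at least $|J|/(4k)$, so the sizes of the swapped sets sum to at most $4k|V(G)|$.
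\end{proof}

\subsection{Finding connected witnesses}

\begin{lemma}\label{lem:connected}
In time $\Ok(\|G\|)$ one can construct $\Ok(1)$ local rules such that, with high probability, every covering set that has a connected witness is exposed by one of them.
\end{lemma}
\begin{proof}
Call a nonempty connected small set $C$ \emph{important} if no connected small set $C'\supsetneq C$ has $|N(C')|\le|N(C)|$. For $W'\subseteq W$ with $|W'|>\frac34|W|$, let $G_{W'}$ be $G$ with a new vertex $t$ adjacent to $W'$. The side of any $v$--$t$ separator of size at most $k$ in $G_{W'}$ avoids $W'$, so it is small. Hence, if $C$ is important and $v\in C$, then $N(C)$ is an important $v$--$t$ separator in $G_{W\sm C}$, with side $C$. Each vertex therefore lies in at most $\Delta=2^{ck}4^k$ important sets.

We list the important sets by sampling seeds, as is natural given~\cite{ALLS}. For every $W'$ and every power of two $\nu\le4|E(G)|$, draw $\Ok(|E(G)|/\nu)$ vertices $v$ with probability proportional to degree, and apply Lemma~\ref{lem:local} to each in $G_{W'}$. With high probability every important set of volume in $(\nu/2,\nu]$ contains a seed, and so is listed. Process the listed sets by decreasing size, and discard a set if it is contained in an already kept set with no more neighbors. Exactly the important sets are kept. Each vertex stores the at most $\Delta$ kept sets containing it, so the total time is $\Ok(\|G\|)$.

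To build one rule, activate each important set independently with probability $\pi=1/(2(k+1)\Delta)$. Put $\Gamma(x)=N(C)$ for some activated $C\ni x$, and $\Gamma(x)=\{x\}$ if there is none. These proposals do not depend on $S$, so we precompute them and the rule is local.

A connected witness for $S$ is contained in an important set $C$ with no more neighbors, and then $C$ is a witness too. Take $J\subseteq N[C]\cap S$ with $|J|=|N(C)|+1$. With probability at least $\pi/2$, the set $C$ is activated and no other activated set meets $J$. Then $\Gamma(J)\subseteq N(C)$, so $S$ is exposed. This event depends only on the pair $(C,J)$, and there are $\Delta n^{\Oh(k)}$ pairs. Hence $\Ok(1)$ independent rules suffice for all $S$ at once.
\end{proof}

\subsection{Shrinking the small sets}

Next we bound the size of all small sets. The idea of doing so by replacing well-linked parts with cliques is from~\cite{Kor,ALLS}.

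\begin{lemma}\label{lem:reduce}
With high probability, one can compute in time $\Ok(\|G\|)$ a connected graph $G^*$ on a vertex set $V^*$ with $W\subseteq V^*\subseteq V(G)$, such that $W$ is an anchor of $G^*$, all small sets of $G^*$ have $2^{\Oh(k)}$ vertices, and every central bag of $G^*$ is a central bag of $G$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:search} and~\ref{lem:connected}, find a covering set $S_0$ with no connected witness, and put $S_1=S_0\cup W$. By (C2), every component of $G-S_1$ has at most $w=k+|W|$ neighbors. Group these components by their neighborhoods. A group with union $P$ and neighborhood $X$ is a part $(P,X)$. Split parts until all are well-linked, discarding those with empty first set. The splitting has depth at most $w$, so each group yields $2^{\Oh(k)}$ parts and releases $2^{\Oh(k)}$ vertices.

Let $(P_j,X_j)$ be the final parts. Obtain $G^*$ from $G$ by deleting every $P_j$ and turning every $X_j$ into a clique. So $V^*$ consists of $S_1$ and the released vertices. For any $Y\subseteq V^*$, vertices of $V^*$ that are connected in $G-Y$ are connected in $G^*-Y$. Hence $G^*$ is connected and $W$ is an anchor of it.

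The \emph{lift} of $C^*\subseteq V^*$ is the set $C=C^*\cup\bigcup\{P_j:X_j\cap C^*\ne\emptyset\}$. We have $N_G(C)\subseteq N_{G^*}(C^*)$, so the lift of a small set is small.

\begin{claim}
Every small set $C$ of $G$ contains $2^{\Oh(k)}$ vertices of $V^*$.
\end{claim}
\begin{proof}
Let $Y=N(C)$. No component $K$ of $G[C]$ is a witness for $S_0$, so $|N[K]\cap S_0|\le k$ and $|N[K]\cap S_1|\le w$. For the same reason, if $K$ meets $S_0$, then it has a neighbor $y\in Y\sm S_0$. In that case $K$ contains one of the at most $k$ neighbors of the component of $y$ in $G-S_0$. So at most $k^2$ components $K$ meet $S_0$, at most $k^2+|W|$ meet $S_1$, and $|C\cap S_1|\le k^3+|W|$.

Consider a component $D$ of $G-S_1$ that meets $C$. At most $k$ of these meet $Y$. Any other one lies in some $K$. Then $N(D)\subseteq N[K]\cap S_1$, and $N(D)\subseteq Y$ if $K$ avoids $S_1$. Hence at most $k+(k^2+|W|)2^w+2^k$ groups meet $C$, and each releases $2^{\Oh(k)}$ vertices.
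\cqed\end{proof}

Applied to lifts, the claim bounds the small sets of $G^*$. Now let $S$ be a central bag of $G^*$.

Let $D$ be a component of $G-S$. If $D$ avoids $V^*$, then it lies in a component of $G-S_0$, which is small. Otherwise $D\cap V^*$ is connected in $G^*-S$, so it lies in a small set $C^*$ of $G^*$. Then $D$ meets the lift $C$ and avoids $N_G(C)\subseteq V^*\sm C^*$, so $D\subseteq C$. Thus $S$ is covering in $G$.

Let $C$ be small in $G$, and put $(A,B)=(N[C],V(G)\sm C)$. Start from $(A\cap V^*,B\cap V^*)$. For each $j$, add $X_j$ to the first side if $|X_j\sm A|\le|X_j\sm B|$, and to the second side otherwise. The result $(A^*,B^*)$ is a separation of $G^*$. By~\eqref{eq:wl}, adding $X_j$ puts at most $|A\cap B\cap P_j|$ new vertices into the separator, so the order is at most $|N(C)|$. Since $A^*\sm B^*\subseteq C$, this set is small in $G^*$. By (C3), $|N[C]\cap S|\le|A^*\cap S|\le|N(C)|$. So $S$ has no witness in $G$.
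\end{proof}

\subsection{Finding disconnected witnesses}

We now assume that every small set has at most $s$ vertices, where $k\le s\le2^{\Oh(k)}$. Call a vertex \emph{light} if its degree is at most $2s$. Vertices of small sets are light. So if $S$ is covering, then all vertices outside $S$ are light, and every component $D$ of $G-S$ has $|N[D]|\le2s$.

\paragraph*{Tight sets}
Fix a covering set $S$ and a component $D$ of $G-S$. Let $F=G_D$ be the graph of the part $(D,N(D))$. For $R\subseteq N[D]$ define
\[
g(R)=|N_F(R)\cap D|-|R\cap S|=|N_F[R]\cap D|-|R|.
\]
The second expression shows that $g$ is submodular. Call $R$ \emph{tight} if $g(R')>g(R)$ for all $R'\subsetneq R$. For $H\subseteq N[D]$, let $\rho(H)$ be the intersection of all minimizers of $g$ among the subsets of $H$. It is itself a minimizer, it is tight, and it can be computed in polynomial time. It contains every tight $R\subseteq H$, because
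\[
g(R\cap\rho(H))\le g(R)+g(\rho(H))-g(R\cup\rho(H))\le g(R).
\]
In particular, $\rho$ is monotone.

\paragraph*{The rule}
Draw independent uniformly random sets $I,Q,Z\subseteq V(G)$. They are drawn once and used for all $S$. Put
\[
H_D=\{v\in N[D]: N_F[v]\cap S\subseteq Q\}\sm(S\sm I).
\]
A set $R\subseteq H_D$ is \emph{alive} if it is tight and $N_F(R)\subseteq Z$. We use the following observation twice.
\begin{enumerate}
\item[$(*)$] If $R\subseteq H$ is alive and $u\in N_F(\rho(H))\sm Z$, then $R\subseteq H\sm N_F[u]$.
\end{enumerate}
Indeed, $u\notin R$ as $R\subseteq\rho(H)$, and $u\notin N_F(R)$ as $u\notin Z$. Start with $H=H_D$, and delete $N_F[u]$ from $H$ as long as such a vertex $u$ exists. By $(*)$, the final set $\rho(H)$ is alive and contains all alive sets. Denote it by $R_D$, and let
\[
U=\{x\in S\cap I: x\text{ is light}\}\cup\bigcup_D(R_D\cap D).
\]
The rule puts $\Gamma(x)=N(K)$ if $x$ lies in a small component $K$ of $G[U]$, and $\Gamma(x)=\{x\}$ otherwise.

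\begin{lemma}\label{lem:rulelocal}
This rule is local.
\end{lemma}
\begin{proof}
Membership in $U$ can be decided in time $s^{\Oh(1)}$, and all vertices of $U$ are light. So a proposal can be computed in time $s^{\Oh(1)}$, by exploring $G[U]$ until $s+1$ vertices are found.

Suppose that swapping $J$ changes $S$ to $S'$ and $U$ to $U'$. The set $S\triangle S'$ has $\Oh(k|J|)$ vertices, all light. Let $M$ consist of $S\triangle S'$ and of all components of $G-S$ or $G-S'$ that are not components of both. Each such component meets $N[S\triangle S']$. So $M$ has $s^{\Oh(1)}|J|$ vertices, all light, and $U\triangle U'\subseteq M$. A proposal can change only within a small component of $G[U]$ or $G[U']$ that meets $N[M]$. We find these components by exploring from every vertex of $N[M]$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{lem:sample}
Let $S$ be a covering set that has a witness but no connected witness. Then $S$ has a witness $C$ such that, with probability at least $2^{-10k}$, we have $C\subseteq U$ and $N(C)\cap U=\emptyset$.
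\end{lemma}
\begin{proof}
Choose a witness $C$ with $|N(C)|$ minimum and, subject to that, with $|C|$ minimum. Put $Y=N(C)$ and $O=V(G)\sm N[C]$. For a component $D$ of $G-S$ put $C_D=C\cap N[D]$. Then $Y\cap D\subseteq N_F(C_D)\subseteq Y$.

\begin{claim}\label{cl:structure}
The following hold.
\begin{enumerate}
\item[(a)] $|C\cap S|\le2k$.
\item[(b)] Every set $C_D$ is tight.
\item[(c)] For every $y\in Y\cap D$ there is a path $\pi_y$ in $F$ from $y$ to $S$ whose vertices other than $y$ lie in $O$.
\end{enumerate}
\end{claim}
\begin{proof}
No component of $G[C]$ is a witness, so each has at most $k$ vertices of $S$. If $|C\cap S|>2k$, then deleting one component leaves a smaller witness with no more neighbors. This proves (a).

For (b), write $f(C')=|N(C')|-|N[C']\cap S|=|N(C')\sm S|-|C'\cap S|$. Suppose that $R\subsetneq C_D$ has $g(R)\le g(C_D)$, and let $C'=C\sm(C_D\sm R)$. We have $N(C')\cap D=N_F(R)\cap D$ and $N(C')\sm(S\cup D)\subseteq N(C)$. Hence $f(C')-f(C)\le g(R)-g(C_D)\le0$. As $N[C']\subseteq N[C]$, this also gives $|N(C')|\le|N(C)|$. So $C'$ is a witness that contradicts the choice of $C$.

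For (c), let $K$ be the set of vertices reachable from $y$ in $F$ through $O$. If $K$ avoids $S$, then $K\subseteq D$ and $N(C\cup K)\subseteq Y\sm\{y\}$. By (A1), the set $C\cup K$ is small. Its closed neighborhood contains $N[C]$, so it is a witness with fewer neighbors, a contradiction.
\cqed\end{proof}

Let $\Ev_1$ be the event that $C\cap S\subseteq I\cap Q$ and $Y\cap S\subseteq Q\sm I$. By (a), it has probability at least $2^{-6k}$. Under $\Ev_1$ we have $C_D\subseteq H_D$ and $H_D\cap Y\subseteq D$. By (b), $C_D\subseteq\rho(H_D\sm Y)$.

Let $v_y$ be the second vertex of $\pi_y$. Let $\Ev_2$ be the event that $v_y\notin\rho(H_D\sm Y)$ for all $D$ and all $y\in Y\cap D$. The next claim uses the uncrossing argument behind the isolating cuts of Li and Panigrahi~\cite{LP}.

\begin{claim}
$\Pr[\Ev_2\mid\Ev_1]\ge2^{-k}$.
\end{claim}
\begin{proof}
Given $\Ev_1$, the sets $H_D$ are determined by $I\cap O$ and $Q\cap O$, which remain uniform and independent. Fix $D$. Write $\rho(H_D\sm Y)=C_D\cup R_1$ with $R_1\subseteq O$. Define $R_2$ in the same way after replacing $Q\cap O$ by $O\sm Q$. We show that $R_1\cap R_2=\emptyset$.

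For $R\subseteq O\cap N[D]$ we have
\[
g(C_D\cup R)=g(C_D)+|N_F(R)\cap D\cap O|-|R\cap S|.
\]
Put $R_1'=R_1\sm N_F[R_2]$ and $R_2'=R_2\sm N_F[R_1]$. The vertices of $S\cap O$ in $N_F[R_1]$ belong to $Q$, and those in $N_F[R_2]$ do not. Hence $R_j'\cap S=R_j\cap S$ for $j=1,2$.

A vertex of $N_F(R_1')$ lies outside $R_2$ and belongs to $N_F(R_1)\cup N_F(R_2)$, and symmetrically for $N_F(R_2')$. In particular, a vertex in both $N_F(R_1')$ and $N_F(R_2')$ lies outside $R_1\cup R_2$, and so is in both $N_F(R_1)$ and $N_F(R_2)$. Therefore
\[
g(C_D\cup R_1')+g(C_D\cup R_2')\le g(C_D\cup R_1)+g(C_D\cup R_2).
\]
Both sets on the right are tight, so $R_j'=R_j$. Thus $R_1$ and $R_2$ are disjoint.

The sets $R_1$ and $R_2$ have the same distribution, so $v_y\notin R_1$ with probability at least $1/2$. As $\rho$ is monotone, this event is decreasing in $I$ and $Q$. There are at most $k$ such events in total, and decreasing events are positively correlated by Harris's inequality~\cite{Harris}.
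\cqed\end{proof}

Fix $I$ and $Q$ for which $\Ev_1$ and $\Ev_2$ hold. The set $Z$ is still random.

\begin{claim}\label{cl:block}
For every $D$ there is a set $B_D\subseteq O$ with $|B_D|\le2|Y\cap D|$ such that $R_D\cap Y=\emptyset$ whenever $B_D\cap Z=\emptyset$.
\end{claim}
\begin{proof}
Start with $H=H_D$ and $B_D=\emptyset$. Write $R=\rho(H)$ and $R^0=\rho(H\sm Y)\subseteq R$. While $R$ meets $Y$, we choose a vertex $u\in N_F(R)\cap O$ as described below, add it to $B_D$, and delete $N_F[u]$ from $H$. If $B_D\cap Z=\emptyset$, then by $(*)$ the set $R_D$ stays inside $H$. It then lies in the final set $R$, which avoids $Y$. So it suffices to bound the number of steps.

As $u\in O$, the set $C_D$ stays inside $H$. Hence $C_D\subseteq R^0$ and $Y\cap D\subseteq N_F(R^0)$ throughout. Define the \emph{gap} as $g(R^0)-g(R)\ge0$. It is at most $|Y\cap D|$, since $g(R\sm Y)\le g(R)+|Y\cap D|$. It does not increase when $H$ shrinks to some $H'$. Indeed, submodularity applied to $\rho(H')$ and $R^0$ gives
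\[
g(\rho(H'\sm Y))+g(R)\le g(\rho(H')\cap R^0)+g(\rho(H')\cup R^0)\le g(\rho(H'))+g(R^0).
\]

\emph{Case 1: some vertex $u\in N_F(R)\cap O$ is not in $N_F(R^0)$.} Choose this $u$. Deleting $N_F[u]$ removes a vertex of $R$, so the minimum of $g$ over $H$ strictly increases, while $R^0$ does not change. The gap drops. Hence this case occurs at most $|Y\cap D|$ times.

\emph{Case 2: $N_F(R)\cap O\subseteq N_F(R^0)$.} Let $K=R\sm(Y\cup R^0)$. The set $N_F(R\sm Y)\cap D$ is contained in $N_F(R^0)\cap D$ and avoids $K$. So
\[
g(R^0)\le g(R\sm Y)\le g(R^0)-|K\cap N_F(R^0)\cap D|-|K\cap S|.
\]
It follows that $K$ avoids both $S$ and $N_F[R^0]$.

Pick $y\in R\cap Y$. Let $u$ be the first vertex of $\pi_y$ after $y$ that is not in $K$. It exists, because $\pi_y$ ends in $S$. We have $u\notin R^0$: this follows from $\Ev_2$ if $u=v_y$, and otherwise from the fact that the predecessor of $u$ lies in $K$. Hence $u\notin R$, so $u\in N_F(R)\cap O$. Choose this $u$.

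We check that $y$ is never picked again. The predecessor of $u$ on $\pi_y$ has been deleted from $H$. So a later choice of $y$ would give a vertex $u'$ that precedes $u$ on $\pi_y$, and therefore lies in the present set $K$. By the condition of Case 2 at that later time, $u'$ is adjacent to the later set $R^0$, which is contained in the present one. This contradicts $K\cap N_F[R^0]=\emptyset$. Hence Case 2 also occurs at most $|Y\cap D|$ times.
\cqed\end{proof}

The sets $B_D$ avoid $Y$ and have at most $2k$ vertices in total. So with probability at least $2^{-3k}$, the set $Z$ contains $Y$ and avoids all $B_D$. Then every $C_D$ is alive, and together with $C\cap S\subseteq I$ this gives $C\subseteq U$. Moreover, $Y\cap U=\emptyset$ by Claim~\ref{cl:block} and because $Y\cap S$ avoids $I$. The overall probability is at least $2^{-6k-k-3k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
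By Lemma~\ref{lem:reduce} we may assume that small sets have at most $s=2^{\Oh(k)}$ vertices. Let $S$ and $C$ be as in Lemma~\ref{lem:sample}, and suppose that the event of that lemma occurs. Then the components of $G[C]$ are small components of $G[U]$, and each vertex of $N(C)\cap S$ proposes itself. So any $|N(C)|+1$ vertices of $N[C]\cap S$ have all their proposals inside $N(C)$, and $S$ is exposed.

The event is determined by $C$, by $S\cap N[C]$, and by the components of $G-S$ that meet $N[C]$. These data involve $s^{\Oh(1)}$ vertices, so there are only $n^{s^{\Oh(1)}}$ distinct events. Hence, with high probability, $2^{10k}s^{\Oh(1)}\log n=\Ok(1)$ independent copies of the rule expose every covering set that has a witness but no connected witness. They are local by Lemma~\ref{lem:rulelocal}. Add the rules of Lemma~\ref{lem:connected} and apply Lemma~\ref{lem:search}. The resulting covering set has no witness.
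\end{proof}

\section{Constructing a lean decomposition: Proof of Theorem~\ref{thm:main}}

\subsection{Gluing step}

We recurse on torsos. In a decomposition of the torso of $(P,X)$, some bag contains the clique $X$. We call one such node the \emph{port}. Part (a) of the next lemma is due to Korhonen~\cite{Kor}.

\begin{lemma}\label{lem:glue}
Each of the following constructions gives a $k$-lean decomposition of $G$.
\begin{enumerate}
\item[(a)] Let $V(G)=P\uplus X\uplus P'$ with $|X|\le k$, where $(P,X)$ and $(P',X)$ are well-linked parts. Take $k$-lean decompositions of the two torsos, and join their ports by an edge.
\item[(b)] Let $S$ be a central bag for some anchor. For every component $D$ of $G-S$, take a $k$-lean decomposition of the torso of $(D,N(D))$, and join its port to a common new node with bag $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases we get a tree decomposition with adhesions of size at most $k$; in (b) this uses (C2). Let $(L,R)$ be a separation of order $\ell\le k$ with $|L\cap\beta(t_1)|>\ell$ and $|R\cap\beta(t_2)|>\ell$. We may exchange the roles of $(L,t_1)$ and $(R,t_2)$.

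It suffices to arrange that $t_1$ belongs to the decomposition of a part $(P,X)$ with
\begin{equation}\label{eq:push}
|X\sm R|\le|(L\cap R)\sm(P\cup X)|.
\end{equation}
Indeed, then $(L\cap(P\cup X),(R\cap P)\cup X)$ is a separation of the torso, of order $|L\cap R\cap(P\cup X)|+|X\sm R|\le\ell$. If $t_2$ belongs to the same decomposition, apply its leanness to $t_1$ and $t_2$. Otherwise the $t_1$--$t_2$ path leaves through the port, along an edge with adhesion $X$. If $|X|\le\ell$ we are done, and if $|X|>\ell$ we apply leanness to $t_1$ and the port.

In (a), we may assume $|X\sm R|\le|X\sm L|$. Then~\eqref{eq:wl} for either part gives~\eqref{eq:push} for the other. So~\eqref{eq:push} holds for the part that contains $t_1$.

In (b), by (A2) we may assume that $L\sm R$ is small. By (C3) we have $|L\cap S|\le\ell$, so $t_1$ belongs to the decomposition of some part $(D,X)$ with $X=N(D)$. The separation $(L\cup N[D],R\sm D)$ has order
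\[
\ell'=|(L\cap R)\sm N[D]|+|X|-|X\sm R|.
\]
If~\eqref{eq:push} fails, then $\ell'<|X|\le k$. The vertices that lie only on the first side form the set $(L\sm R)\cup D$, which is then small by (A1). As $X\subseteq S$, fact (C3) gives $|X|\le\ell'$, a contradiction.
\end{proof}

For graphs with $2^{\Oh(k)}$ vertices we can afford polynomial time, and use the following lemma.

\begin{lemma}\label{lem:base}
In time $2^{\Oh(k)}\|G\|^{\Oh(1)}$ one can find either an anchor or a $k$-lean decomposition of $G$.
\end{lemma}
\begin{proof}
Start with a single bag. If some bag has at least $ck$ vertices, test any $ck$ of them. They either form an anchor, or a separation of order at most $k$ has at least $ck/4>k$ of them on each side, which gives a lean witness. If all bags have fewer than $ck$ vertices, look for a lean witness by trying all pairs of nodes and all subsets of their bags. Whenever a lean witness is found, apply Lemma~\ref{lem:refine}.

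Put $\psi(a)=3^a$ for $a\le2k+2$, and $\psi(a)=3^{2k+2}(a-2k-1)$ for $a\ge2k+2$. If $b'\le b<a$ and $b+b'\le a+2k$, then $\psi(b)+\psi(b')<\psi(a)$. This is clear for $a\le2k+2$. If $b'<2k+2<a$, then $\psi(b')<3^{2k+2}\le\psi(a)-\psi(b)$. If $b'\ge2k+2$, it follows from the bound on $b+b'$. Thus every refinement decreases $\sum_t\psi(|\beta(t)|)$. The initial value $2^{\Oh(k)}|V(G)|$ bounds both the number of steps and the number of nodes.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decompositions of different components can be joined by edges with empty adhesions, so assume that $G$ is connected. All torsos below are then connected too. A call on a graph with $p$ vertices first applies Lemma~\ref{lem:NI}, and then proceeds as follows.

If $p<2^{ck}$, apply Lemma~\ref{lem:base}. If it gives a decomposition, return it. If it gives an anchor, compute a central bag by Theorem~\ref{thm:central}, recurse on the torsos, and apply Lemma~\ref{lem:glue}(b). Each torso has fewer than $p$ vertices.

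If $p\ge2^{ck}$, draw a random set $W$ of $ck$ vertices and test whether it is an anchor. In the two cases below we assume that $W$ has the property of Lemma~\ref{lem:FM}. If the size bounds stated there turn out to fail, we draw $W$ again. With high probability $\Oh(k+\log n)$ attempts suffice.

\emph{Case 1: $W$ is an anchor.} Compute a central bag $S$, recurse on the torsos, and apply Lemma~\ref{lem:glue}(b). Every component $D$ of $G-S$ is small. So $N[D]$ avoids a component of $G-N(D)$ with at least $0.7p$ vertices, and each torso has at most $0.3p$ vertices.

\emph{Case 2: $W$ is not an anchor.} We obtain a set $X$ of size at most $k$ such that every component of $G-X$ contains at most $3/4$ of $W$, and hence has at most $0.8p$ vertices. Group the components into two sets $P,P'$ of size at least $p/10$ each. While one of the parts $(P,X)$ and $(P',X)$ is not well-linked, split it and keep the resulting part $(P_1,X_1)$ with the larger first set. The new pair of parts is $(P_1,X_1)$ and $(V(G)\sm(P_1\cup X_1),X_1)$.

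Each round decreases $|X|$, so there are at most $k$ rounds. The side that is split goes from $a$ vertices to at least $(a-k)/2$, and the other side does not shrink. So in the end both sides have at least $2^{-k}p/10-k\ge2^{-k}p/20>k$ vertices. Recurse on the two torsos and apply Lemma~\ref{lem:glue}(a).

It remains to bound the running time. Apart from reading its input, recursing, and finding the ports, a call takes time $\Ok(p)$. It creates torsos of total size $\Oh(k^2p)$. The number of vertices drops by a factor of $1-2^{-k}/20$ or better while $p\ge2^{ck}$, and by at least one afterwards. So the depth is $\Ok(1)$.

Define the \emph{excess} of a call as $\max(0,p-k)$. The excesses of its children sum to at most its own. In Case 2 this holds because $|X|\le k$. For a central bag it holds because the child for $D$ has excess at most $|D|$, and $|S|>k$ by (C1). A call with children has $p\ge ck$, so $p$ is at most twice its excess. Hence each level of the recursion costs $\Ok(n)$, besides the time $\Oh(m)$ spent on the original input. The output has size $\Ok(n)$, and ports are found by scanning it once per level.

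There are $\Ok(n)$ calls, so with high probability all of them succeed. We abort if the time bound is exceeded.
\end{proof}

\section{Decompositions in polynomial time: Proof of Theorem~\ref{thm:poly}}

\subsection{Near-optimal unbreakability}

Here $W$ is an arbitrary set of vertices, and no anchor is needed.

\begin{lemma}\label{lem:lp}
Given $G$, a set $W\subseteq V(G)$, and an integer $\tau\ge1$, one can find in polynomial time a set $S\supseteq W$ such that
\begin{enumerate}
\item[(i)] every component of $G-S$ has at most $\lambda=6\tau/5$ neighbors, and
\item[(ii)] every $C\subseteq V(G)\sm W$ with $|N(C)|\le\tau$ satisfies $|C\cap S|=\Oh(\tau\log(\tau+1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use a spreading metric, in the sense of~\cite{ENRS}. For $x\colon V(G)\to[0,1]$, let $d(v,u)$ be the minimum $x$-weight of a $v$--$u$ path, counting all its vertices. Minimize $x(V(G))$ subject to the existence, for every vertex $v$, of functions $f_v,y_v\colon V(G)\to[0,1]$ with
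\[
f_v(u)\ge1-d(v,u)\ \ \text{for all }u,\qquad f_v|_W=0,\qquad y_v(u)\ge f_v(u')-f_v(u)\ \ \text{for all }uu'\in E(G),\qquad\sum_uy_v(u)\le\tau.
\]
This is a linear program with one constraint for each path, and shortest paths give a separation oracle. It is feasible with $x\equiv1$. Fix an optimal solution.

\begin{claim}\label{cl:opt}
Every set $C$ as in (ii) has $x(C)\le\tau$.
\end{claim}
\begin{proof}
Reset $x$ to $0$ on $C$ and to $1$ on $N(C)$. For $v\in C$, let $f_v$ and $y_v$ be the indicator functions of $C$ and $N(C)$. For $v\notin C$, keep $f_v$ and $y_v$. A path from such a vertex either avoids $C$ and does not get lighter, or meets $N(C)$ and has weight at least $1$. So the new solution is feasible, and optimality gives $x(N[C])\le|N(C)|$.
\cqed\end{proof}

Call a set \emph{admissible} if it avoids $W$ and has at most $\lambda$ neighbors. Let $B(v)=\{u:d(v,u)\le1/6\}$. For $\theta$ uniform in $(0,5/6)$, the set $\{u:f_v(u)>\theta\}$ contains $B(v)$, avoids $W$, and has at most $\frac65\sum_uy_v(u)\le\lambda$ neighbors in expectation. So we can compute an admissible set $C_v\supseteq B(v)$.

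Start with $S=V(G)$. We keep the invariant that every component of $G-S$ lies in an admissible set, which implies $W\subseteq S$. Each of the following two steps decreases $|S|$.

\emph{Step 1.} Consider the sets $C_v$, and for each component $D$ of $G-S$ an admissible set containing $D$, found by a minimum cut. If one of these sets $C$ has $|N[C]\cap S|>|N(C)|$, replace $S$ by $(S\sm C)\cup N(C)$. The invariant is kept, as in Lemma~\ref{lem:swap}. When this step does not apply, (i) holds and $|B(v)\cap S|\le\lambda$ for all $v$.

\emph{Step 2.} Suppose that Step 1 does not apply, and put $\eta=\lceil12(1+\ln\lambda)\rceil$. Find a set $C$ that minimizes the submodular function $\eta\,x(C)+|N(C)\sm S|-|C\cap S|$. If the minimum is nonnegative, stop. By Claim~\ref{cl:opt}, (ii) then holds with the bound $(\eta+1)\tau$. Otherwise take the set $K$ from the next claim, and replace $S$ by the smaller set $(S\sm C)\cup N(C)\cup K$. A new component either avoids the old set $S$, or is a component of $G[C]-K$ that meets it. In both cases it lies in an admissible set.

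\begin{claim}
One can find $K\subseteq C$ with $|K|\le\eta\,x(C)$ such that every component of $G[C]-K$ that meets $S$ lies in some $B(v)$.
\end{claim}
\begin{proof}
We use the rounding of C\u{a}linescu, Karloff, and Rabani~\cite{CKR}, in the local form used by Lee~\cite{Lee}. Draw $r$ uniformly from $(0,1/12]$ and order $S$ at random. A vertex $v\in S$ \emph{reaches} $u$ if $d(v,u)-x(u)<r$. Assign $u$ to the first vertex $v$ that reaches it, if there is one, and call $u$ \emph{cut} if $d(v,u)\ge r$. Let $K$ be the set of cut vertices in $C$.

Every vertex of $S$ reaches itself. If $u$ is assigned to $v$ and is not cut, then $v$ reaches all neighbors of $u$. So all vertices of a component of $G[C]-K$ that meets $S$ are assigned to the same $v$, and they lie in $B(v)$.

We show that $u$ is cut with probability at most $\eta\,x(u)$. This is trivial if $x(u)>1/12$. Otherwise only the at most $\lambda$ vertices of $S\cap B(u)$ can reach $u$. The $j$-th nearest of them cuts $u$ only if $r$ falls into an interval of length $x(u)$ and this vertex precedes the $j-1$ nearer ones. This has probability at most $12x(u)/j$, and summing over $j$ gives the bound.

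To derandomize, try the polynomially many relevant values of $r$, and build the order by conditional expectations. Given a prefix of the order, an unassigned vertex $u$ is cut with probability equal to the fraction of vertices that would cut it among those that reach it.
\cqed\end{proof}

After at most $|V(G)|$ steps the algorithm stops, with (i) and (ii) satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
We recurse on connected sets $D$ with $|N(D)|\le3k$, starting from the components of $G$. Let $W$ consist of $N(D)$ and one vertex of $D$. Apply Lemma~\ref{lem:lp} to the graph $G_D$ with $\tau=k+\lfloor(3k+1)/2\rfloor$. Create a node with the resulting bag $S$, and obtain its children by recursing on the components of $G[D\sm S]$. Each of them has at most $6\tau/5<3k+1$ neighbors. Every call puts a new vertex into a bag, so there are at most $n$ calls.

Let $(A,B)$ be a separation of $G_D$ of order at most $k$. By symmetry, $A\sm B$ contains at most half of $W$. Then the set $(A\cap B)\cup(A\cap W)$ has at most $\tau$ vertices and contains all neighbors of $C=A\sm(B\cup W)$. Hence $|A\cap S|\le\tau+|C\cap S|=\Oh(k\log(k+1))$. So $S$ is unbreakable already in $G_D$, and therefore in $G$.
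\end{proof}

\subsection{Optimal adhesion}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
Start with a single bag, and keep all adhesions of size at most $k$. Let $S$ be a bag with $|S|>2k+1$. For $v\in S$, let $C_v$ consist of $v$ and the components of $G-S$ adjacent to $v$. Then $Z_v=\{v\}\cup N(C_v)$ is a subset of $S$.

If $|Z_v|\le k+1$ for some $v$, then $Z_v$ and any equally large subset of $S\sm\{v\}$ form a lean witness, since $N(C_v)$ separates them. Otherwise shrink each $Z_v$ to $k+1$ vertices, and test all pairs $Z_u,Z_v$ for being a lean witness.

Suppose that no lean witness is found, and let $(A,B)$ have order at most $k$. Every component of $G-S$ has at most $k$ neighbors, so at most $k^2$ of the sets $C_v$ meet $A\cap B$. If both $A$ and $B$ contained more than $k^2$ vertices of $S$, we would have $C_u\subseteq A\sm B$ and $C_v\subseteq B\sm A$ for some $u,v$. Then $Z_u\subseteq A$ and $Z_v\subseteq B$ would be a lean witness. So $S$ is $(k^2,k)$-unbreakable.

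Whenever a lean witness is found, apply Lemma~\ref{lem:refine}, which divides the node of $S$. Then contract all edges between nested bags, so that at most $n$ nodes remain. As in~\cite{CKL}, the sum $\sum_t\max(0,|\beta(t)|-2k-1)$ strictly decreases, so there are at most $n$ rounds. In the end every bag has at most $2k+1$ vertices or is $(k^2,k)$-unbreakable.
\end{proof}

\section{Conclusions}

We have shown that a $k$-lean decomposition can be computed in time single-exponential in $k$ and near-linear in $n$, and that nearly optimal unbreakability can be reached in polynomial time. We end with three questions.

First, can the polylogarithmic factor in Theorem~\ref{thm:main} be removed, and can the algorithm be derandomized? Lemma~\ref{lem:sample} seems to be the main obstacle to the latter, as its proof does not reduce to prescribing the colors of $\Oh(k)$ vertices in advance.

Second, is an exponential dependence on $k$ necessary for the exact parameters? We do not prove a matching lower bound.

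Third, can the factor $\log k$ in Theorem~\ref{thm:poly}(a) be lowered to $\sqrt{\log k}$? This would match the approximation of treewidth in~\cite{FHL}.

\appendix

\section{Refining a tree decomposition: Proof of Lemma~\ref{lem:refine}}\label{app}

\begin{proof}
The construction is that of~\cite{BD}. Let $\Pi$ be the $t_1$--$t_2$ path in $T$. For a vertex $x$, let $T_x$ be the subtree of nodes whose bags contain $x$, and let $d(x)$ be its distance from $\Pi$. Among the $Z_1$--$Z_2$ separators of minimum size, choose $X$ to minimize $\sum_{x\in X}d(x)$. This takes one weighted minimum cut computation. We have $|X|<z\le k+1$.

Take a separation $(A_1,A_2)$ with $A_1\cap A_2=X$ and $Z_j\subseteq A_j$. By Menger's theorem there are disjoint $Z_1$--$Z_2$ paths, one through each $x\in X$. Let $P_x^j$ be the subpath from $x$ to $Z_j$. Apart from $x$, it lies in $A_j\sm X$.

For $j=1,2$, let $X_t^j$ be the set of those $x\in X\sm\beta(t)$ for which $t$ lies on the path from $T_x$ to $t_{3-j}$. Put $\beta^j(t)=(\beta(t)\cap A_j)\cup X_t^j$. Then $(T,\beta^j)$ is a tree decomposition of $G[A_j]$ with $X\subseteq\beta^j(t_{3-j})$. Join the node $t_2$ of the first copy to the node $t_1$ of the second. This gives a tree decomposition of $G$, in which the new edge has adhesion $X$.

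For $x\in X_t^1$, the path $P_x^2$ ends in $\beta(t_2)$, so it meets $\beta(t)$ in a vertex $v_x\in A_2\sm A_1$. These vertices are distinct and do not belong to $\beta^1(t)$. Hence $|\beta^1(t)|\le|\beta(t)|$. The same argument applies to adhesions, and to the second copy. Also $|\beta^1(t)|+|\beta^2(t)|\le|\beta(t)|+2|X|$. Call $t$ \emph{$j$-full} if $|\beta^j(t)|=|\beta(t)|$.

\begin{claim}
If $t$ is $1$-full, then $t\ne t_2$ and $\beta^2(t)\subseteq\beta^2(t')$, where $t'$ is the neighbor of $t$ towards $t_2$.
\end{claim}
\begin{proof}
Fullness gives
\begin{equation}\label{eq:full}
\beta(t)\cap A_2=(\beta(t)\cap X)\cup\{v_x:x\in X_t^1\}.
\end{equation}
This set has at most $|X|<|Z_2|$ vertices, so $t\ne t_2$. Each of its vertices is the only vertex of $\beta(t)$ on some path $P_x^2$. That path must meet $\adh(tt')$, so the vertex lies in $\beta(t')$.

It remains to consider $x\in X_t^2$. If $t\notin\Pi$, or if $T_x$ lies in the component of $T-t$ containing $t'$, then $x\in\beta^2(t')$ by construction. Otherwise $t\in\Pi$, and $T_x$ lies in a component of $T-t$ that avoids $\Pi$. Then $x\in X_t^1$ and $d(x)>0$.

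Obtain $X'$ from $X$ by replacing every $x'\in X_t^1$ with $v_{x'}$. Follow any path from $Z_2$ to $Z_1$ up to its first vertex in $X\cup\beta(t)$. This vertex lies either in $\beta(t)\cap A_2$, or in $X$ with its subtree on the side of $t'$. By~\eqref{eq:full} it belongs to $X'$. So $X'$ is a separator of the same size as $X$. Since $d(v_{x'})=0$, its total distance is smaller, a contradiction.
\cqed\end{proof}

The symmetric statement holds for $2$-full nodes. For each $j$-full node $t$, contract its copy in $(T,\beta^{3-j})$ into its neighbor towards $t_{3-j}$, keeping the bag of that neighbor. This creates no new adhesions. The nodes that are neither $1$-full nor $2$-full are the divided ones.

Suppose that no node of $\Pi$ is divided. As $t_2$ is not $1$-full and $t_1$ is not $2$-full, $\Pi$ has an edge $tt'$, with $t'$ closer to $t_2$, such that $t$ is $1$-full and $t'$ is $2$-full. By~\eqref{eq:full} and its mirror image, every vertex of $\adh(tt')$ belongs to $X$, or is the unique vertex associated with some $x\in X_t^1$, or with some $x\in X_{t'}^2$. The sets $X\cap\adh(tt')$, $X_t^1$, and $X_{t'}^2$ are pairwise disjoint. Hence $|\adh(tt')|\le|X|<z$, which contradicts the definition of a lean witness.
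\end{proof}

\end{document}
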